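\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\ch}{\mathcal H}
\newcommand{\cv}{\mathcal V}
\newcommand{\ce}{\mathcal E}
\newcommand{\ci}{\mathcal I}
\newcommand{\cw}{\mathcal W}
\newcommand{\ul}{\underline}
\newcommand{\ov}{\overline}
\newcommand{\uD}{\underline{\mathcal D}}
\newcommand{\uG}{\underline G}
\newcommand{\uK}{\underline K}
\newcommand{\uO}{\underline\Omega}
\newcommand{\ug}{\underline{\mathfrak g}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}

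\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{theo}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[pro]{Definition}
\newtheorem{rem}[pro]{Remark}
\numberwithin{equation}{section}

\title[Branching laws for highest weight representations]{Branching laws for unitary highest weight representations and real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We restrict an arbitrary unitary highest weight representation, scalar or vector valued, singular or not, to the group of a real bounded symmetric domain. We prove that the discrete part has finite length, and that the continuous part is a finite sum, indexed by tripotents, of representations induced from $L^2$-spaces on symmetric cones. The coefficients of these $L^2$-spaces are the discrete parts of the same branching problem on the boundary faces. The intertwining operators come from Fourier--Jacobi coefficients, and the Plancherel density is that of the cone multiplied by a quotient of $\Gamma$-functions.
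\end{abstract}

\maketitle

\section{Introduction}

Let $\uD$ be a bounded symmetric domain and $\uG$ a covering of its connected automorphism group. A unitary highest weight representation $\pi$ of $\uG$ acts on a Hilbert space of holomorphic functions on $\uD$ with values in a finite dimensional space $F$. For $F=\C$ these representations are parametrised by the Wallach set \cite{RV}. For general $F$ there are again singular parameters, at which the functions satisfy differential equations. An antilinear involution of $\uD$ cuts out a real form $\D=G/K$, and the problem is to decompose $\pi$ under $G$. Tensor products $\pi_1\otimes\ov\pi_2$ are the special case $\uD=\D\times\ov\D$.

For the holomorphic discrete series the restriction is $L^2(G\times_KF)$ \cite{Re,Ho,OO}. In the scalar case the density of this equivalence is the symbol of the Berezin transform, computed in \cite{UU,vDP,Z1,Ne}. For smaller parameters non-tempered series of various dimensions appear. Neretin \cite{Ne} found them for scalar representations of classical groups, by analytic continuation of a spherical Plancherel formula; see also \cite{vDH,OZ}. Minimal representations are treated in \cite{Z2,Se}, and discrete components are constructed in \cite{NO,Z3}. Merigon and Sepp\"anen \cite{MS} decomposed the scalar representations at all discrete Wallach points when $\D$ is a symmetric cone. They found a single series, whose density contains the $c$-function of a cone of smaller rank, and they pointed to the lack of a general method at small parameters.

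Less is known for vector valued $\pi$, where multiplicities occur and spherical functions no longer suffice. If $\pi$ occurs in a tensor power of an oscillator representation, one can pass to a dual pair \cite{Ho} and use the Plancherel decomposition of Howe duality \cite{Sak}. This leaves out the general points of the continuous range and the exceptional groups. Tensor products in a stable range are studied in \cite{DS}.

In this paper we prove one Plancherel theorem for all real forms and all $\pi$. (For tensor products we assume that the two central characters differ by a character of finite order.) A real tripotent $e$ determines a parabolic subgroup $P_e$ of $G$, a symmetric cone $\Omega_e$, and a boundary face of $\uD$ with its own real form. It also determines a Fourier--Jacobi module $\pi^e$. This is a finite sum of unitary highest weight representations for the face, and its character is read off from that of $\pi$. Write $X(\cdot)$ for the discrete part of a restriction to a real form. We show that it always has finite length and that
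\[
\pi|_G\ \simeq\ X(\pi)\ \oplus\ \bigoplus_{e\neq0}\ \Ind_{P_e}^G\,L^2\big(\Omega_e,X(\pi^e)\big)_+ .
\]
Here $e$ runs over the finitely many $K$-orbits of nonzero tripotents, and the sign $+$ selects positive frequencies on the cone. We also determine the intertwining operators and the Plancherel density (Theorem~\ref{T:Pl}).

Thus every continuous series, tempered or not, is obtained with its exact multiplicity from finitely many discrete components in lower rank. The theorem of \cite{MS} is the case in which all nonzero coefficients $X(\pi^e)$ are trivial. As in other Plancherel theorems of this form, the discrete part is not given by a closed list. We confine its parameters to a finite set, and the Plancherel formula then determines it recursively (Remark~\ref{R:disc}).

We do not use analytic continuation in the highest weight, which is why singular representations need no separate treatment. Instead we let a vector concentrate at a boundary face of $\D$. In the limit it generates a representation induced from the cone, and the limit can be converted into an isometric embedding in $\pi$. This idea is due to Bernstein, and was developed for spherical varieties in \cite{SV,DKKS}. Two points are specific to our argument. First, the exponent with the largest imaginary part is automatically simple and unitary. The embedding can therefore be constructed, by Cook's method for wave operators, before anything is known about the spectrum. Secondly, the Cayley identity for the cone shows that these embeddings exhaust the continuous spectrum.

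Section 2 fixes the notation. Section 3 computes the Fourier--Jacobi modules and relates them to the cones $\Omega_e$. In Section 4 we study conical functionals and prove the finiteness theorem. Section 5 contains the Plancherel theorem and some special cases. The construction of wave operators applies to any reductive group and is given in the appendix. For the discrete branching laws attached to holomorphic involutions, see \cite{Ko,Na}.

\section{Jordan triples and principal series}

Let $Z$ be a positive Hermitian Jordan triple, not necessarily simple, with unit ball $\uD=\uG/\uK$, where $\uG$ is a connected covering of the connected automorphism group. Let $\tau$ be an antilinear involutive automorphism of $Z$. Let $G$ be the connected subgroup with Lie algebra $\fg=\ug^\tau$, and $K=G\cap\uK$. Then $\D=\uD\cap Z^\tau=G/K$.

\emph{We assume that $K$ is compact.} If $\uD$ is irreducible this holds even for the universal covering, since $\mathfrak k\subset[\ul{\mathfrak k},\ul{\mathfrak k}]$, and $G$ is then linear. For $\pi_1\otimes\ov\pi_2$ it can be arranged whenever the central characters differ by a character of finite order.

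The structure theory below can be found in \cite{Lo,Sat}. For $z\in Z$ let $X_z\in\ug$ be the infinitesimal transvection with value $z$ at the origin. Fix a frame $(c_1,\dots,c_r)$ of $Z^\tau$. The $X_{c_j}$ form an orthogonal basis of a Cartan subspace $\fa$ of $\fg$. In the dual basis, the nonzero weights of $\fa$ in $\ug$ are among the $\pm\epsilon_i\pm\epsilon_j$ and $\pm\epsilon_i$. The \emph{support} of $\zeta=\sum\zeta_jX_{c_j}$ is the tripotent $e=\sum\sgn(\zeta_j)c_j$. From the form of the weights,
\begin{equation}\label{E:supp}
\alpha(X_e)>0\ \Longrightarrow\ \alpha(\zeta)>0\qquad\text{for every root }\alpha .
\end{equation}
Every tripotent of $Z^\tau$ is $K$-conjugate to such an $e$.

Fix $e\neq0$ of this form, with Peirce decomposition $Z=Z_2\oplus Z_1\oplus Z_0$. We often omit $e$ from the notation. The space $Z_2$ is the complexification of a Euclidean Jordan algebra $\ul V$ with unit $e$, cone $\uO$ and determinant $\ul\Delta$. Let $\ul V=V\oplus V^-$ be the decomposition into eigenspaces of $\tau$. Then $V$ is a Euclidean Jordan algebra with cone $\Omega=\Omega_e=\uO\cap V$.

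Put $Y=X_e$ and $a_t=\exp tY$. The eigenspaces $\ug_j$ of $\ad Y$, $-2\le j\le2$, define opposite parabolic subgroups $\ul P=\ul M\,\ul N$ and $\ul P^-$ of $\uG$, where $\ul\fn=\ug_1\oplus\ug_2$. They also define parabolic subgroups $P=MN$ and $\ov P=M\ov N$ of $G$. Let $\delta(m)=|\det\Ad(m)|_\fn|$, and define $\rho$ by $\delta(a_t)=\mathrm e^{2\rho t}$. Let $\ug^e$ be the Lie algebra of the face $\uD\cap Z_0$, and $\fg^e=\ug^e\cap\fg$. With $\uK_e$ and $K_e$ the stabilisers of $e$, put
\[
\ul S=\uK_e\exp X_{Z_0},\qquad S=K_e\exp X_{Z_0^\tau}.
\]
Then $\ul M/\ul S=\uO$ and $M/S=\Omega$. The algebra $\fm$ is the direct sum of three ideals: the algebra $\fl$ of $GL(\Omega)$, which is generated by $X_V$, the algebra $\fg^e$, and a compact ideal.

The partial Cayley transform at $e$ commutes with $\tau$ and maps $\uD$ onto a Siegel domain in $Z$ with base point $e$. There $\ug_2$ acts by the translations $z_2\mapsto z_2+ix$, $x\in\ul V$, and $\fg_2$ corresponds to $V^-$. The group $\uK_e$ acts linearly, and so does $X_x$ for $x\in\ul V$, namely by $2x\square e$.

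Let $(\pi,\ch)$ be an irreducible unitary highest weight representation of $\uG$, realised on $F$-valued holomorphic functions. We write $\ch^\infty$ for the $\uG$-smooth vectors. On the Siegel domain, translations act without multiplier, and linear maps act with the constant multiplier given by $F$. The joint spectrum of $\ug_2$ lies in the closure of $\uO$. On $\uD$, the space $F$ of constants is cyclic for $G$, because a function orthogonal to $\pi(G)F$ vanishes on $\D$.

For a minimal parabolic subgroup $Q=M_0AN_Q$ of $G$, where $A=\exp\fa$, let $I_Q(\vartheta,\lambda)$ be the smooth normalised principal series. We use two standard facts \cite[Ch.~3, 10, 11]{Wa}, \cite{KS}.
\begin{enumerate}
\item[(R1)] The smooth vectors $\sigma^\infty$ of an irreducible unitary representation embed continuously in some $I_Q(\vartheta,\lambda)$.
\item[(R2)] For each $\vartheta$ there is a closed discrete set $\Gamma_\vartheta=-\Gamma_\vartheta\subset\R$ such that the standard intertwining operator $I_Q(\vartheta,\lambda)\to I_{Q'}(\vartheta,\lambda)$ is regular and bijective if $\lambda(\alpha^\vee)\notin\Gamma_\vartheta$ for all roots $\alpha$ separating $Q$ from $Q'$.
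\end{enumerate}
A \emph{conical functional of weight $\lambda$ for $Q$} is a nonzero continuous linear form $\beta$ with $\beta(an\cdot u)=a^{\lambda+\rho_Q}\beta(u)$ for $an\in AN_Q$. Evaluation at the identity in (R1) produces one.

\begin{lem}\label{L:move}
Let $\sigma^\infty\subset I_Q(\vartheta,\lambda)$. Let $\zeta\in\fa$ have support $e$, and assume that $\alpha(\zeta)=0$ whenever $\lambda(\alpha^\vee)\in\Gamma_\vartheta$. Then $\sigma^\infty$ has a conical functional of weight $\lambda$ for some $Q'$ with $N_{Q'}\supset N_e$.
\end{lem}

\begin{proof}
Let the roots of $Q'$ be those that are positive on $\zeta$, together with the roots of $Q$ that vanish on $\zeta$. Apply (R2) and \eqref{E:supp}.
\end{proof}

The imaginary part of the infinitesimal character of $\sigma$ is $\xi=\operatorname{Im}\lambda\in\fa^*\simeq\fa$. It is well defined up to the restricted Weyl group.

\begin{defin}
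The \emph{type} of $\sigma$ is the $K$-orbit of the support of $\xi$. We write $\ch=\bigoplus_e\ch_e$ for the decomposition of $\pi|_G$ by types, and $X(\pi)=\ch_0$.
\end{defin}

So $X(\pi)$ is by definition the part with real infinitesimal character. That it is the discrete part is one of the things to be proved.

\section{Fourier--Jacobi modules}

Let $\ch_\circ$ be the spectral subspace of $\ug_2$ for the open cone $\uO$. Let $\cv=\cv_e$ be the space of vectors in $\ch^\infty$ whose spectrum is a compact subset of $\uO$. Since $\Ad(\exp x)$ is polynomial in $x\in\ug_2$, the spectral multipliers in $C_c^\infty(\uO)$ act continuously on $\ch^\infty$, and $\ug$ does not enlarge spectra. Hence $\cv$ is dense in $\ch_\circ$ and stable under $\ug$ and $\ul P$.

The form $(e\,|\,[u,u'])$ on $\ug_1$ is symplectic. By the imprimitivity theorem and the Stone--von Neumann theorem,
\begin{equation}\label{E:mackey}
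\ch_\circ\simeq\Ind_{\ul S\,\ul N}^{\ul P}(\omega\otimes\pi^e),
\end{equation}
where $\omega$ is the Schr\"odinger--Weil representation and $(\pi^e,\ch^e)$ is a unitary representation, possibly zero, of the metaplectic covering of $\ul S$. This is the \emph{Fourier--Jacobi module} of $\pi$. By \cite{Po}, a vector $v\in\cv$ is a smooth section in \eqref{E:mackey}, whose values are smooth vectors for $\ul N$.

Let $\mathcal P(\cdot)$ denote polynomial functions. The $\uK$-character of $\pi$ has the form $\Theta\otimes\mathcal P(Z)$, where $\Theta$ is a finite dimensional virtual representation. If $\ch$ contains all polynomials then $\Theta=F$. In general $\Theta$ is given by Enright's formula \cite{En}. Results related to the next proposition are in \cite{He,Ya}.

\begin{pro}\label{P:FJ}
Under $\ug^e$, the representation $\pi^e$ is a finite sum of unitary highest weight representations. Its $\uK_e$-character is
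\[
\Theta\otimes(\det Z_1)^{1/2}\otimes\mathcal P(Z_0).
\]
\end{pro}

\begin{proof}
Evaluation at a point of the Siegel domain is given by smooth vectors. Their span is dense and $\ul P$-stable, so their values are total in each fibre of \eqref{E:mackey}. Their dependence on $z_2$ is determined by the translations. Hence
\[
v(z)=\int_{\uO}\mathrm e^{-(z_2|\eta)}\,v_\eta(z_1,z_0)\,d\eta\qquad(v\in\cv),
\]
and $v(1)\mapsto v_e$ identifies $\omega\otimes\pi^e$ with a Hilbert space $\mathcal F$ of $F$-valued holomorphic functions of $(z_1,z_0)$.

The element $C=i(\mathrm{id}-e\square e)$ of $\ul{\mathfrak k}_e$ grades $\mathcal P(Z_1\oplus Z_0)\otimes F$, with finite dimensional pieces. The polynomials in $\mathcal F$ are dense, and they are spanned by the homogeneous components of the functions $v_e$. They are therefore stable under differentiation. So their graded dual is $(S(Z_1\oplus Z_0)\otimes F^*)/I_e$, where $I_\eta$ denotes the space of constant coefficient operators that kill all $v_\eta$.

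Let $I\subset S(Z)\otimes F^*$ be the space of constant coefficient operators that kill $\ch$. It is the same in the bounded and the Siegel realisations. Indeed, the functionals supported at a point form a generalised Verma module, and $I$ is its maximal proper submodule. Thus $\mathcal M=(S(Z)\otimes F^*)/I$ is the graded dual of the $\uK$-finite vectors of $\pi$.

We claim that $I_e$ is the specialisation of $I$ at $\partial_{z_2}=-e$. It clearly contains this specialisation. For the converse, let $\mathbf L$ be the centraliser of $e\square e$ in the complexification of the linear group defined by $\uK$. It acts projectively on each graded piece $E$ of $S(Z_1\oplus Z_0)\otimes F^*$. Its orbit through $e$ is the affine variety $\{\ul\Delta\ne0\}$. The stabiliser is the complexification of the image of $\uK_e$, and so preserves $I_e\cap E$. The spaces $I_\eta\cap E$, $\eta\in\uO$, are therefore fibres of an algebraic subbundle of the trivial bundle $E$ over this variety. Any element of $I_e\cap E$ extends to a polynomial section $p(\eta)$. The operator $p(-\partial_{z_2})$ kills $\ch_\circ$, and $\ul\Delta(\partial)\ch^\infty\subset\ch_\circ$. Hence $(\ul\Delta\,p)(-\partial_{z_2})\in I$, which proves the claim.

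Each $C$-eigenspace of $\mathcal M$ is a finitely generated equivariant $S(Z_2)$-module, so it is locally free over the open orbit. A minimal free resolution of $\mathcal M$ over $S(Z)$ thus remains exact after specialisation. This gives the character $\Theta\otimes\mathcal P(Z_1\oplus Z_0)$ for $\mathcal F$. In the Fock model, $\omega$ has character $(\det Z_1)^{-1/2}\otimes\mathcal P(Z_1)$, and the formula follows.

In particular $iC$ is semibounded on $\ch^e$, with finite dimensional eigenspaces. So $\pi^e$ is a direct sum of highest weight representations of $\ug^e$. The constant vector fields in $Z_1\oplus Z_0$ lie in $(\ul\fn+\ug^e)_\C$. Hence this sum splits the finitely generated module $(S(Z_1\oplus Z_0)\otimes F^*)/I_e$, and it must be finite.
\end{proof}

For example, let $\uD$ be irreducible with Peirce constant $d$, and let $e$ have non-maximal rank $k$ in $Z$. For the scalar representation with Wallach parameter $\alpha$ one gets $\pi_\alpha^e=\pi_{\alpha-kd/2}$ if $\alpha\ge kd/2$, and $\pi_\alpha^e=0$ otherwise.

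The vectors in $\cv$ have the following concentration property.

\begin{lem}\label{L:decay}
Let $v\in\cv$ and $w\in\ch^\infty$. For every $k$, as $t\to+\infty$,
\[
\la\pi(a_tga_{-t})v,w\ra=O(\mathrm e^{-kt}),
\]
uniformly for $g$ in compact subsets of $\uG\setminus\ul P^-$.
\end{lem}

\begin{proof}
Regard $\eta\in\uO$ as an element of $\ug_{-2}\simeq\ug_2^*$. Its Jacobson--Morozov parabolic subgroup is $\ul P^-$. Suppose that $\Ad(g)\eta\in\ug_{-2}$. Its centraliser has dimension $\dim\ug_0+\dim\ug_1$, which forces $[\ug_0,\Ad(g)\eta]=\ug_{-2}$. So $\Ad(g)\eta$ lies in the open complex orbit in $\ug_{-2}$ and has the same Jacobson--Morozov parabolic. Hence $g\in\ul P^-$.

Let $(U_i)$ be a basis of $\bigoplus_{j\le1}\ug_j=\ug_{-2}^\perp$, and let $x_i$ be the $\ug_2$-component of $\Ad(g)^{-1}U_i$. For $g\notin\ul P^-$ we have just shown that $\sum(x_i|\eta)^2>0$ on $\uO$. Using spectral multipliers we can therefore write $v=\sum\pi(x_i)v_i$. The $v_i$ have spectrum in that of $v$, and stay bounded in $\ch^\infty$ when $g$ stays in a compact set.

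Put $X_i=\mathrm e^{-2t}\Ad(a_tg^{-1})U_i$ and $g_t=a_tga_{-t}$. Both $X_i-x_i$ and $\Ad(g_t)X_i$ are $O(\mathrm e^{-t})$, and
\[
\la\pi(g_t)v,w\ra=-\sum_i\la\pi(g_t)v_i,\pi(\Ad(g_t)X_i)w\ra-\sum_i\la\pi(g_t)\pi(X_i-x_i)v_i,w\ra .
\]
Each term is $\mathrm e^{-t}$ times a matrix coefficient of the same kind, with vectors in bounded sets. Iterate $k$ times.
\end{proof}

Taking $g$ in the unit sphere of a homogeneous norm on $N$, we see that $\la\pi(n)v,w\ra$ decreases rapidly on $N$. We now compute its integral.

The involution $\tau$ changes the sign of the symplectic form on $\ug_1$. Its two eigenspaces are therefore $S$-stable Lagrangians. Realise $\omega$ on $L^2(\fg_1)$, so that $N$ acts by translations and the other Lagrangian by modulations. Over $S$, the Weil representation is the natural action on $L^2(\fg_1)$ times a character of finite order. We absorb this character into $\pi^e$, which becomes a representation of $S$ itself. For $v\in\cv$, the value $v(1)$ is a Schwartz function $\fg_1\to\ch^e$. Define
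\[
\mathrm{FJ}(v)=\int_{\fg_1}v(1)(u)\,du,\qquad Rv(m)=\delta(m)^{1/2}\,\mathrm{FJ}(\pi(m)^{-1}v)\quad(m\in M).
\]
For a unitary representation $X$ of $S$ we write $L^2(\Omega,X)=\Ind_S^MX$.

\begin{pro}\label{P:N}
The map $R$ sends $\cv$ onto a dense subspace of $L^2(\Omega,\pi^e)$. It intertwines $\delta^{-1/2}\pi|_M$ with left translation. For a suitable normalisation of the invariant measure on $\Omega$,
\[
\int_N\la\pi(n)v,w\ra\,dn=\la Rv,Rw\ra\qquad(v,w\in\cv).
\]
\end{pro}

\begin{proof}
Since $S$ acts orthogonally on $\fg_2$, we have $\mathrm{FJ}(\pi(s)v)=\delta(s)^{1/2}\pi^e(s)\mathrm{FJ}(v)$. So $Rv$ is a smooth compactly supported section, and the equivariance is clear.

Suppose that $y\in\ch^e$ is orthogonal to all $\mathrm{FJ}(v)$. Applying modulations, we see that the Fourier transform of $\la v(1)(\cdot),y\ra$ vanishes. The values $v(1)$ are dense, so $y=0$. Thus $R\cv$ has dense values at each point. It is also a $C_c^\infty(\Omega)$-module, and hence it is dense.

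Write $\la\pi(n)v,w\ra$ as an integral over $\uO$ by means of \eqref{E:mackey}. By Fourier inversion, integration over $\fg_2\simeq V^-$ reduces it to an integral over $\uO\cap V=\Omega$. For Schwartz functions on $\fg_1$,
\[
\int_{\fg_1}\la f(\cdot-u),f'\ra\,du=\Big\la\int f,\int f'\Big\ra .
\]
The integral over $N$ is therefore the integral of $\la Rv(m),Rw(m)\ra$ against a smooth positive measure on $\Omega$. By equivariance this measure is $M$-invariant.
\end{proof}

Lemma~\ref{L:decay} and Proposition~\ref{P:N} are the hypotheses of Appendix~\ref{A}. From now on we use its results and its notation $\ce$, $J_t$, $D$, $I$, $U$, $h$, $q$, $\cw$.

\section{Conical functionals and the discrete part}

The space $\cv$ is in general not dense in $\ch^\infty$. It nevertheless detects almost all conical functionals. Let $\Gamma_F\subset\R$ be the union of the sets $\pm f+\frac12\Z$, where $f$ is zero or an eigenvalue of some $2c_j\square c_j$ on $F$.

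\begin{pro}\label{P:con}
Let $\beta$ be a conical functional of weight $\lambda$ on $\ch^\infty$, for some $Q$ with $N_Q\supset N_e$. Assume that $\lambda(X_{c_j})\notin\Gamma_F$ for every $c_j$ occurring in $e$. Then $\beta$ does not vanish on $\cv_e$.
\end{pro}

\begin{proof}
After changing signs and order, $e=c_1+\dots+c_k$, and $(c_1,\dots,c_k)$ is a Jordan frame of $V$. Write $\beta=\la\cdot,\phi\ra$, where the distribution vector $\phi$ is a nonzero holomorphic function on the Siegel domain. The group $AN_Q$ is transitive on the real form, so $\phi(e)\neq0$. Restrict $\phi$ to the tube $\uO+i\ul V$. Being invariant under $\fg_2$, it is independent of the $V^-$-variable.

The subgroup $T$ with Lie algebra $\fl\cap(\fa+\fn_Q)$ is a triangular group of $\Omega$. It acts linearly, and
\[
\phi(te)=t^{\bar\lambda+\rho_Q}F(t)\phi(e)\qquad(t\in T).
\]
By Lie's theorem, the span of $F(T)\phi(e)$ has a $T$-eigencovector $\varepsilon$, and necessarily $\varepsilon(\phi(e))\neq0$. So $\varepsilon\circ\phi$ is a nonzero multiple of a power function $\Delta_{\mathbf s}$ of $V$, for a suitable order of the frame. Here
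\[
2s_j=\ov{\lambda(X_{c_j})}+\rho_Q(X_{c_j})+f_j,
\]
with $f_j$ an eigenvalue of $2c_j\square c_j$ on $F$. Since $\rho_Q(X_{c_j})\in\frac12\Z$, no $s_j$ lies in $\frac12\Z$.

Suppose that $\beta$ vanishes on $\cv$. Then the Fourier transform of the tempered function $x\mapsto\phi(e+ix)$ is supported on the boundary of the cone, where $\ul\Delta=0$. Hence $\ul\Delta(\partial)^n\Delta_{\mathbf s}=0$ for large $n$. The restriction of $\ul\Delta$ to $V$ is a product of powers of the determinants of the simple factors of $V$. On a factor of rank $k'$ and Peirce constant $d'$, the Cayley identity \cite[VII.1]{FK} reads
\[
\Delta(\partial)\Delta_{\mathbf s}=\prod_{j=1}^{k'}\Big(s_j+\tfrac{d'}2(k'-j)\Big)\,\Delta_{\mathbf s-1}.
\]
So some $s_j$ lies in $\frac12\Z$, a contradiction.
\end{proof}

Consider a direct integral decomposition $\int^\oplus\sigma$ of a closed $G$-stable subspace of $\ch$. Since $\ch^\infty$ is nuclear, the projection onto it is given almost everywhere by nonzero continuous $G$-maps $\ell_\sigma:\ch^\infty\to\sigma^\infty$ \cite{Be,Fr}. If $\sigma$ is irreducible, $\ell_\sigma$ has dense range.

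Let $\beta$ be a continuous linear map from $\sigma^\infty$ to a Hilbert space, with
\begin{equation}\label{E:beta}
\beta(\sigma(a_tn)u)=\mathrm e^{(\rho+\nu)t}\beta(u)\qquad(n\in N).
\end{equation}
Let $x=\ph\otimes v\in\ce$, with $\ph$ supported in $NM\ov N$. Since $nm\bar na_{-t}=na_{-t}m(a_t\bar na_{-t})$, we have
\begin{equation}\label{E:b}
\lim_{t\to\infty}\mathrm e^{\nu t}\beta(\ell_\sigma J_tx)=b(x):=\int_{g=nm\bar n}\ph(g)\,\beta(\sigma(m)\ell_\sigma v)\,dg .
\end{equation}
Moreover $b(Dx)=\nu\,b(x)$, and $b(x)\to\beta(\ell_\sigma v)$ when $\ph$ runs through an approximate identity.

To handle null sets we fix a countable set $\ce_0$ of tensors $\ph\otimes v$. Here $v$ runs through a dense sequence in $\cv$, for the topology of $\ch^\infty$. The function $\ph$ runs through an approximate identity supported in $NM\ov N$, together with its derivatives by a basis of $U(\fg)$.

\begin{lem}\label{L:fatou}
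For almost every $\sigma$, each $\beta$ as in \eqref{E:beta} with $\operatorname{Re}\nu<0$ vanishes on $\ell_\sigma\cv$.
\end{lem}

\begin{proof}
By Lemma~\ref{L:limit}, $J_tx$ is bounded in $t$. By Fatou's lemma, almost every $\sigma$ satisfies $\liminf_{n\to\infty}\sum_i\|\ell_\sigma J_nx_i\|^2<\infty$ for every finite family $(x_i)$ in $\ce_0$. Since $\beta$ is bounded by finitely many derivatives, $\beta(\ell_\sigma J_nx)$ has a bounded subsequence for each $x\in\ce_0$. So $b(x)=0$ by \eqref{E:b}, and the lemma follows.
\end{proof}

We can now exclude continuous families of complementary series. Let $\Gamma$ be the union of $\Gamma_F$ and of the sets $\Gamma_\vartheta$ for the $M_0$-types $\vartheta$ in $F$. Let $\mathcal A\subset\fa$ consist of the coroots and of the vectors $\sum n_jX_{c_j}$ with $n_j\in\{0,\pm1\}$. Call $\lambda\in\fa^*$ a \emph{vertex} if the vectors $H\in\mathcal A$ with $\lambda(H)\in\Gamma$ span $\fa$. A bounded set contains only finitely many vertices.

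\begin{theo}\label{T:fin}
The representation $X(\pi)$ is a finite sum of irreducible representations. Each has multiplicity at most $\dim F$, and embeds in a principal series $I_Q(\vartheta,\lambda)$ in which $\vartheta$ occurs in $F$ and $\lambda$ is a vertex.
\end{theo}

\begin{proof}
Decompose $X(\pi)$ into irreducibles $\sigma$, and embed $\sigma^\infty$ in $I_Q(\vartheta,\lambda)$, with $\lambda$ real. Since $F$ is cyclic, almost every $\sigma$ contains a $K$-type of $F$. So $\vartheta$ occurs in $F$. By unitarity, the Casimir eigenvalue of $\sigma$ is at most that of this $K$-type, so $\lambda$ is bounded.

Assume that $\sigma$ satisfies Lemma~\ref{L:fatou} for all the finitely many $e$, and that $\lambda$ is not a vertex. Choose $\zeta\neq0$ in $\fa$ orthogonal to every $H\in\mathcal A$ with $\lambda(H)\in\Gamma$, and let $e$ be its support. Then $\zeta$ is not orthogonal to $X_e$, nor to $X_{c_j}$ for any $c_j$ occurring in $e$. So the values of $\lambda$ on these vectors are not in $\Gamma$. In particular $\lambda(X_e)\neq0$. Replacing $\zeta$ by $-\zeta$ if necessary, we may assume that $\lambda(X_e)<0$.

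Lemma~\ref{L:move} gives an $N_e$-invariant conical functional $\beta$ of weight $\lambda$ on $\sigma^\infty$. By Proposition~\ref{P:con}, $\beta\circ\ell_\sigma$ does not vanish on $\cv_e$. This contradicts Lemma~\ref{L:fatou}.

Hence only finitely many $\sigma$ occur. An intertwining operator $\ch\to\sigma$ is determined by its restriction to $F$, and the $K$-type multiplicities of $\sigma$ are at most the dimensions of the $K$-types. This gives the bound.
\end{proof}

\section{The intertwining operators and the Plancherel theorem}

By Proposition~\ref{P:FJ} and Theorem~\ref{T:fin}, the part $X(\pi^e)$ of $\pi^e$ with real $\fg^e$-infinitesimal character has finite length. It is stable under $S$. Under $\fl\oplus\fg^e$ we therefore have a finite sum
\begin{equation}\label{E:bundle}
L^2(\Omega,X(\pi^e))=\bigoplus_iL^2(\Omega,E_i)\otimes\sigma_i ,
\end{equation}
where the $\sigma_i$ are irreducible and the $E_i$ are homogeneous vector bundles of finite rank on the cone. Harish-Chandra's Plancherel theorem \cite{HC} for $GL(\Omega)$ decomposes this space. For a trivial bundle the density is $|c_\Omega|^{-2}$.

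For an irreducible representation $\kappa$ of $M$, the imaginary part $\xi$ of the infinitesimal character is an element of $V\oplus Z_0^\tau$, defined up to $K_e$. In \eqref{E:bundle} its second component is zero. Let
\[
L^2(\Omega,X(\pi^e))_+=\int^\oplus\kappa\,dm_e(\kappa)
\]
be the part where $\xi\in\Omega$, each $\kappa$ being repeated according to its multiplicity. For $v\in\cv$ let $\widehat v(\kappa)$ be the component of $Rv$ at $\kappa$. It is the Fourier transform, on the cone, of the Fourier--Jacobi coefficient of $v$.

By \eqref{E:supp}, every root of $\fn$ is positive on $\xi$. Embed $\kappa^\infty$ in a principal series of $M$. Then (R2) shows that the standard intertwining operator
\[
A_\kappa:\Ind_{\ov P}^G\kappa\to\Ind_P^G\kappa,\qquad A_\kappa y(g)=\int_Ny(gn)\,dn,
\]
is regular and bijective. One has $A_\kappa^*A_\kappa=\mu_e(\kappa)^{-1}$, where $\mu_e$ is Harish-Chandra's $\mu$-function. It is the product, over the reduced roots of $\fn$, of the rank one Plancherel factors at the parameter of this principal series. In particular it is a quotient of $\Gamma$-functions \cite{KS,HC}.

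\begin{theo}[The Plancherel Theorem]\label{T:Pl}
Let $\pi$ be a unitary highest weight representation of $\uG$, and let $e$ run over representatives of the $K$-orbits of nonzero tripotents of $Z^\tau$.
\begin{enumerate}[(i)]
\item There is a unitary equivalence
\[
\pi|_G\ \simeq\ X(\pi)\ \oplus\ \bigoplus_e\ \Ind_{P_e}^G\,L^2\big(\Omega_e,X(\pi^e)\big)_+ .
\]
The first term has finite length, and the others have no irreducible subrepresentation.
\item There is a family of continuous $G$-maps $T_\kappa:\ch^\infty\to(\Ind_{P_e}^G\kappa)^\infty$, unique almost everywhere, such that for each $v\in\cv_e$ one has $T_\kappa v(1)=\widehat v(\kappa)$ almost everywhere. These maps realise the equivalence, and
\[
\|f\|^2=\|f_0\|^2+\sum_e\int\|T_\kappa f\|^2\,\mu_e(\kappa)\,dm_e(\kappa)\qquad(f\in\ch^\infty),
\]
where $f_0$ is the projection of $f$ on $X(\pi)$.
\end{enumerate}
\end{theo}

\begin{proof}
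Fix $e$. Proposition~\ref{P:wave} gives an isometric $G$-map
\[
\cw:\Ind_{\ov P}^G\,L^2(\Omega,\pi^e)^{\fn}\to\ch ,
\]
where the superscript denotes the part on which $\xi$ is positive on the roots of $\fn$. Two such $\xi$ that are conjugate under the Weyl group of $G$ are conjugate under that of $M$, since both can be made dominant by the latter. The part of type $e$ in the source is therefore induced from the part of $L^2(\Omega,\pi^e)$ where $\xi\in\Omega$. As $\fg^e$ is an ideal of $\fm$ contained in $\mathfrak s$, this part is $L^2(\Omega,X(\pi^e))_+$. We obtain an isometry
\[
\cw_e:\int^\oplus\Ind_{\ov P}^G\kappa\,dm_e(\kappa)\to\ch_e .
\]

We show next that $\cw_e$ is onto. Let $\ch'$ be the orthogonal complement of its range in $\ch_e$. It is orthogonal to the whole range of $\cw$. Suppose that $\ch'\ne0$, and decompose it into irreducibles $\sigma$. By \eqref{E:wave}, the projection of $u_{\phi,x}(t)$ on $\ch'$ is $O(\mathrm e^{-t})$. Summing the squared norms over integer times, we find that for almost every $\sigma$
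\begin{equation}\label{E:zero}
\ell_\sigma J_n\big(q(\sigma,D)x\big)\to0\qquad\text{for all }x\in\ce_0 .
\end{equation}
Since $\ce_0$ contains all derivatives, the convergence holds in $\sigma^\infty$.

As $\sigma$ has type $e$, it embeds in some $I_Q(\vartheta,\lambda)$ in which $\zeta=\operatorname{Im}\lambda$ has support $e$. Lemma~\ref{L:move} applies, because $\Gamma_\vartheta$ is real. It gives a conical functional $\beta$ satisfying \eqref{E:beta} with $\nu=\lambda(Y)=ih(\sigma)$. Now $q(\sigma,\nu)=1$. So \eqref{E:b} and \eqref{E:zero} give $b(x)=0$ for $x\in\ce_0$, and $\beta\circ\ell_\sigma$ vanishes on $\cv$. But $\lambda(X_{c_j})$ is not real when $c_j$ occurs in $e$. This contradicts Proposition~\ref{P:con}. Hence $\ch'=0$.

The unitary operators $\mu_e(\kappa)^{1/2}A_\kappa$ let us replace $\ov P$ by $P$, and the equivalence in (i) follows. The group $a_t$ acts on $\Omega$ by dilations, hence with Lebesgue spectrum on $L^2(\Omega,\pi^e)$. So the function $h$ of the infinitesimal character has no eigenvector in $\ch_e$. Together with Theorem~\ref{T:fin}, this proves (i).

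For (ii), let $\ell_\kappa:\ch^\infty\to(\Ind_{\ov P}^G\kappa)^\infty$ be the components of $\cw_e^*$, and put $T_\kappa=A_\kappa\ell_\kappa$. The formula for $\|f\|^2$ is then immediate, and it remains to compute $T_\kappa v(1)$. Apply $\cw_e^*$ to \eqref{E:wave} and argue as for \eqref{E:zero}. For almost every $\kappa$ and all $x=\ph\otimes v\in\ce_0$ we get
\[
\mathrm e^{inh(\kappa)}\,\ell_\kappa J_n\big(q(\kappa,D)x\big)\to(Ix)_\kappa
\]
in the smooth topology. Apply $\beta(y)=A_\kappa y(1)$, which satisfies \eqref{E:beta} with $\nu=ih(\kappa)$. The left side tends to $b(x)$. The function $(Ix)_\kappa$ has compact support in $N\ov P/\ov P$, so $\beta$ is given on it by the convergent integral over $N$. Thus
\[
b(x)=\int_{g=nm\bar n}\ph(g)\,\delta(m)^{1/2}\kappa(m)\widehat v(\kappa)\,dg .
\]
Letting $\ph$ run through the approximate identity gives $T_\kappa v(1)=\widehat v(\kappa)$. Any given $v$ can be included in $\ce_0$.

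Finally, let $T:\ch^\infty\to(\Ind_P^G\kappa)^\infty$ be a nonzero continuous $G$-map. Composing $f\mapsto Tf(1)$ with a conical functional of $\kappa$ gives a conical functional on $\ch^\infty$ to which Proposition~\ref{P:con} applies. So $Tv(1)$ cannot vanish for all $v$ in a dense subset of $\cv$. This proves uniqueness.
\end{proof}

\begin{rem}
For linear $G$, in particular whenever $\uD$ is irreducible, the representations $\Ind_P^G\kappa$ are irreducible. This follows from Vogan's reduction to real infinitesimal character \cite[Theorem 16.10]{Kn} and induction in stages. It was not used in the proof.
\end{rem}

For $\uD=\D\times\ov\D$ with $\D$ irreducible, the real tripotents are those of $\D$, and they are classified by their rank. The theorem takes the following form.

\begin{cor}
Let $\pi_1,\pi_2$ be unitary highest weight representations of a simple Hermitian group of real rank $r$, whose central characters differ by a character of finite order. Let $\pi_i^{(k)}$ be their Fourier--Jacobi modules at a tripotent of rank $k$. Then
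\[
\pi_1\otimes\ov\pi_2\ \simeq\ X(\pi_1\otimes\ov\pi_2)\ \oplus\ \bigoplus_{k=1}^r\Ind_{P_k}^G\,L^2\Big(\Omega_k,X\big(\pi_1^{(k)}\otimes\ov{\pi_2^{(k)}}\big)\Big)_+ ,
\]
and all the discrete parts $X(\cdot)$ have finite length.
\end{cor}

\begin{rem}
Let $\D$ be an irreducible symmetric cone of rank $r$. Tripotents are classified by their signature $(l_+,l_-)$, and $\Omega_e$ is the product of the cones of ranks $l_+$ and $l_-$. The central dilation of $\fg^e$ acts trivially on $X(\pi^e)$, since its eigenvalues there are both real and imaginary. By Mautner's lemma, $X(\pi^e)$ is the finite dimensional space of $\ug^e$-invariants in $\pi^e$. Proposition~\ref{P:FJ} then makes the decomposition explicit for every $\pi$.

At the scalar Wallach point $ld/2$, $0<l<r$, this space is the trivial representation if $l_++l_-=l$, and is zero otherwise. The $l+1$ terms join into one integral over $\lambda\in\R^l/\mathfrak S_l$, cut according to the signs of the $\lambda_j$. The Gindikin--Karpelevich product for $\mu_e$ telescopes, and the density is a constant times
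\[
|c^{(l)}(\lambda)|^{-2}\prod_{j=1}^l\left|\frac{\Gamma\big(\frac d4(r-l+1)+i\lambda_j\big)}{\Gamma\big(-\frac d4(r-l-1)+i\lambda_j\big)}\right|^2 ,
\]
where $c^{(l)}$ is the $c$-function of the cone of rank $l$. This is the Plancherel theorem of \cite{MS}.
\end{rem}

\begin{rem}\label{R:disc}
The projection of $F$ generates $X(\pi)$, and for $u,u'\in F$ part (ii) gives
\[
\la\pi(g)u_0,u_0'\ra=\la\pi(g)u,u'\ra-\sum_e\int\la g\cdot T_\kappa u,T_\kappa u'\ra\,\mu_e(\kappa)\,dm_e(\kappa).
\]
The first term on the right is given by the automorphy factor at the origin. The others involve only discrete parts for faces of lower rank. So $X(\pi)$ is determined by induction on the rank. We do not evaluate this expression in closed form.
\end{rem}

\appendix

\section{Wave operators}\label{A}

Let $(\pi,\ch)$ be a unitary representation of a connected real reductive group $G$ of Harish-Chandra's class. Let $Y\in\fa$ be such that $\ad Y$ has integer eigenvalues, and define $a_t$, $P=MN$, $\ov P$, $\delta$ and $\rho$ as in Section 2. We normalise Haar measures so that $dg=\delta(m)^{-1}dn\,dm\,d\bar n$ for $g=nm\bar n$.

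Let $\cv$ be a space of smooth vectors, stable under $\fg$ and $P$. Let $R$ be a linear map from $\cv$ onto a dense space of smooth vectors of a unitary representation $(\varrho,\mathcal K)$ of $M$. We assume:
\begin{enumerate}[(a)]
\item $\la\pi(a_tga_{-t})v,w\ra=O(\mathrm e^{-kt})$ for all $k$ and all $v,w\in\cv$, locally uniformly in $g\in G\setminus\ov P$;
\item $R$ intertwines $\delta^{-1/2}\pi$ with $\varrho$, for $M$ and for $\fm$, and $\la Rv,Rw\ra=\int_N\la\pi(n)v,w\ra\,dn$.
\end{enumerate}

Let $\ci=\Ind_{\ov P}^G\varrho$, with squared norm $\int_N\|y(n)\|^2dn$. Let $\ce=C_c^\infty(G)\otimes\cv$, with $G$ acting on the first factor, and let $D=\pi(Y)-\rho$ act on the second. Define $G$-maps $J_t:\ce\to\ch$ and $I:\ce\to\ci$ by
\begin{align*}
J_t(\ph\otimes v)&=\mathrm e^{\rho t}\,\pi(\ph)\pi(a_{-t})v,\\
I(\ph\otimes v)(g)&=\int_M\int_{\ov N}\ph(gm\bar n)\,\delta(m)^{-1/2}\varrho(m)Rv\,d\bar n\,dm .
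\end{align*}
Then $\frac d{dt}J_t=-J_tD$. Also
\begin{equation}\label{E:I}
\la I(\ph\otimes v),y\ra=\int_G\ph(g)\la Rv,y(g)\ra\,dg\qquad(y\in\ci),
\end{equation}
so $I$ has dense range.

\begin{lem}\label{L:limit}
For $x,x'\in\ce$ we have $\lim_{t\to\infty}\la J_tx,J_tx'\ra=\la Ix,Ix'\ra$.
\end{lem}

\begin{proof}
Let $x=\ph\otimes v$, $x'=\psi\otimes w$ and $\chi=\psi^**\ph$. Then
\[
\la J_tx,J_tx'\ra=\mathrm e^{2\rho t}\int_G\chi(g)\la\pi(a_tga_{-t})v,w\ra\,dg .
\]
Choose a homogeneous norm on $N$ with $|a_tna_{-t}|=\mathrm e^t|n|$, and let $B$ be its closed unit ball. By (a), only $g\in\ov PB$ contributes to the limit. Put $\bar p=\bar nm$ and $\bar p_t=a_t\bar pa_{-t}$. After rescaling $n$, this contribution is
\[
\int_{|n|\le\mathrm e^t}\chi(\bar p\,a_{-t}na_t)\,\la\pi(\bar p_tn)v,w\ra\,\delta(m)\,d\bar n\,dm\,dn ,
\]
where $\bar p$ stays in a fixed compact set.

If $n=a_sn_0a_{-s}$ with $|n_0|=1$ and $0\le s\le t$, then $\bar p_tn=a_s(\bar p_{t-s}n_0)a_{-s}$, and $\bar p_{t-s}n_0$ stays in a compact subset of $G\setminus\ov P$. By (a) the integrand is $O((1+|n|)^{-k})$, uniformly in $t$. Dominated convergence and (b) give the limit
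\[
\int\chi(\bar nm)\,\delta(m)^{1/2}\la\varrho(m)Rv,Rw\ra\,d\bar n\,dm=\la I(\chi\otimes v)(1),Rw\ra .
\]
By \eqref{E:I} this equals $\la Ix,Ix'\ra$.
\end{proof}

Let $\Sigma$ be the space of Hermitian characters of the centre $\mathfrak Z$ of $U(\fg_\C)$. Bounded Borel functions on $\Sigma$ act on every unitary representation of $G$. Let $\ch^\flat$ be the Banach space of bounded functions $[0,\infty)\to\ch$ modulo those that tend to zero, with the norm $\limsup\|\cdot\|$. By Lemma~\ref{L:limit}, $Ix\mapsto(J_tx)_t$ extends to an isometric $G$-map $\mathcal J:\ci\to\ch^\flat$.

\begin{lem}\label{L:calc}
The map $\mathcal J$ commutes with $C_0(\Sigma)$.
\end{lem}

\begin{proof}
A symmetric element $z\in\mathfrak Z$ is essentially self-adjoint on $I\ce$, which is a dense invariant space of smooth vectors \cite{Po}. So $(z\pm i)I\ce$ is dense, and on it $\mathcal J$ commutes with $(z\pm i)^{-1}$. The closed algebra generated by these resolvents contains $C_0(\Sigma)$.
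\end{proof}

Extend $\fa$ to a Cartan subalgebra, with complex Weyl group $W$. Call an infinitesimal character parameter $\Lambda$ \emph{$\fn$-positive} if every root of $\fn_\C$ is positive on $\operatorname{Im}\Lambda$. Let $U\subset\Sigma$ be the open set of characters that have an $\fn$-positive parameter. Let $\mathcal K^\fn$ be the part of $\mathcal K$ whose $\fm$-infinitesimal character is $\fn$-positive. Consider the polynomial
\[
p(\Lambda,T)=\prod_{Y'\in W\cdot Y}(T-\Lambda(Y'))=\sum_jz_j(\Lambda)T^j,\qquad z_j\in\mathfrak Z .
\]

\begin{lem}\label{L:root}
If $\Lambda$ is Hermitian and $\fn$-positive, then $\Lambda(Y)$ is a simple and purely imaginary root of $p(\Lambda,\cdot)$.
\end{lem}

\begin{proof}
Choose positive roots, containing those of $\fn_\C$, for which $\operatorname{Im}\Lambda$ is dominant. For $Y'\neq Y$ in $W\cdot Y$, the difference $Y-Y'$ is a nonnegative combination of simple coroots. It is not orthogonal to $Y$, so a coroot of $\fn_\C$ occurs in it. Hence $\operatorname{Im}\Lambda(Y)>\operatorname{Im}\Lambda(Y')$, and the root is simple. Since $\Lambda$ is Hermitian and $Y$ is real, the set of roots is stable under $T\mapsto-\ov T$. This map preserves imaginary parts, so it fixes $\Lambda(Y)$.
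\end{proof}

Write $\Lambda(Y)=ih(\Lambda)$ for this root, and put
\[
q(\Lambda,T)=\frac{p(\Lambda,T)}{(T-ih)\,p'(\Lambda,ih)}=\sum_jq_j(\Lambda)T^j .
\]
The functions $h$ and $q_j$ are continuous on $U$. The polynomial $q$ equals $1$ at $ih$ and vanishes at the other roots of $p$. For $\phi\in C_c(U)$ and $x\in\ce$ set
\[
u_{\phi,x}(t)=\sum_j(\phi q_j)\cdot J_t(D^jx).
\]

\begin{pro}\label{P:wave}
Let $\Pi$ be the projection of $\ci$ on $\Ind_{\ov P}^G\mathcal K^\fn$. There is an isometric $G$-map $\cw:\Ind_{\ov P}^G\mathcal K^\fn\to\ch$ such that
\begin{equation}\label{E:wave}
\mathrm e^{ith}\,u_{\phi,x}(t)=\cw(\phi\,\Pi Ix)+O(\mathrm e^{-t}).
\end{equation}
\end{pro}

\begin{proof}
For $X\in\fg_j$ we have $J_t(\ph\otimes\pi(X)v)=\mathrm e^{-jt}J_t((\ph*X)\otimes v)$. So $J_t=O(\mathrm e^{-t})$ on each element of $C_c^\infty(G)\otimes\pi(\fn)\cv$. The Harish-Chandra homomorphism from $\mathfrak Z$ to the centre of $U(\fm_\C)$ gives
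\[
\sum_jz_j(Y-\rho)^j\in\fn\,U(\fg_\C).
\]
Hence $\sum_jz_jJ_t(D^jx)=O(\mathrm e^{-t})$, and
\[
\Big(\frac d{dt}+ih\Big)u_{\phi,x}(t)=-\frac{\phi}{p'(\cdot,ih)}\sum_jz_jJ_t(D^jx)=O(\mathrm e^{-t}).
\]
Since $h$ is real, $\mathrm e^{ith}u_{\phi,x}(t)$ converges, with error $O(\mathrm e^{-t})$.

Let $Y$ act on $\ci$ through $\varrho$, so that $ID=YI$. On a component of $\mathcal K$ with infinitesimal character $\Lambda$, it acts by the root $\Lambda(Y)$ of $p$. Over $U$, Lemma~\ref{L:root} shows that this root is $ih$ exactly when $\Lambda$ is $\fn$-positive. Therefore $\sum_j\phi q_jI(D^jx)=\phi\,\Pi Ix$, and by Lemma~\ref{L:calc} the class of $u_{\phi,x}$ in $\ch^\flat$ is $\mathcal J(\phi\,\Pi Ix)$.

The vectors $\phi\,\Pi Ix$ span a dense subspace of $\Pi\ci$. On this subspace the limit $\cw y=\lim_t\mathrm e^{ith}(\mathcal Jy)(t)$ exists, and it is isometric and $G$-equivariant because $\mathcal J$ is. It extends by continuity.
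\end{proof}

\end{document}
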